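\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\begin{document}
\title{Complete equidistribution of sparse subsets of horocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that consecutive terms of a horocycle orbit, sampled at the times $j^{1+\gamma}$, are asymptotically independent and uniformly distributed, whatever the initial point. This holds on every compact quotient of $\SL_2(\R)$ for $0<\gamma<1/3$, and on almost every closed hyperbolic surface of genus $g$ for $0<\gamma<2g-2$. The second range contains the squares in every genus. For arbitrary $\gamma$, on almost every surface, every orbit equidistributes along a set of scales of lower density at least $1-3/(6g-5)$.
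\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}
\subsection{General introduction.}
Let $\Gamma$ be a cocompact lattice in $G=\SL_2(\R)$, let $\mu$ be the invariant probability measure on $X=\Gamma\backslash G$, and let $n(t)$ be the horocycle flow. A conjecture of Shah \cite{Sh} predicts that the sequence $xn(j^{1+\gamma})$ is equidistributed for \emph{every} $x\in X$ and every $\gamma>0$. Venkatesh \cite[Thm.~3.1]{V} proved this for $\gamma$ below a threshold that depends on the spectral gap and is at most $1/48$. Tanis and Vishe \cite{TV} reached $\gamma<1/26$. Flaminio, Forni and Tanis \cite{FFT} reached $\gamma<1/13$, which appears to be the published record.

We strengthen the conclusion of these theorems as well as their range. Call a sequence $(z_j)$ in $X$ \emph{completely equidistributed} if, for every $k$, the blocks $(z_j,\dots,z_{j+k-1})$ are equidistributed in $(X^k,\mu^k)$. Such a sequence has the block statistics of independent random points. This plainly fails for $\gamma=0$. Our results are as follows; each holds for every initial point.

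\begin{enumerate}
\item For every $\Gamma$ and $0<\gamma<1/3$, the sequence $xn(j^{1+\gamma})$ is completely equidistributed. Ordinary equidistribution persists for $\gamma<1/3+\delta_\Gamma$, with some $\delta_\Gamma>0$ (Thm.~\ref{thm:every}).
\item Let $g\geq2$ and $0<\gamma<2g-2$. On almost every closed hyperbolic surface of genus $g$, the sequence is completely equidistributed (Thm.~\ref{thm:ae}). In particular this covers the squares, in every genus.
\item Let $\gamma>0$ be arbitrary. On almost every closed surface of genus $g$, the first $N$ terms become equidistributed as $N\to\infty$ in a set of lower logarithmic density at least $1-3/(6g-5)$ (Thm.~\ref{thm:all}).
\end{enumerate}

We do not prove Shah's conjecture in full. In particular we do not treat the squares on any prescribed surface. We give no rates of convergence.

\subsection{Discussion of method: shearing and counting.}
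Consider a set of times in $[0,T)$ with gaps of size $K$, and call an orbit \emph{biased} if its sample at these times is far from uniform. Two nearby orbits follow one another up to a slowly varying shift in time. Suppose that, for both of them, the statistics of the sample on some interval are repeated on each of its short subintervals. Then the statistics are nearly invariant under all the shifts that occur, and the orbits cannot be biased. A martingale argument shows that statistics do repeat at almost all scales.

It follows that biased orbits which can be told apart in time $T$ can, for the most part, be told apart in time $K$. In a $d$-parameter family of lattices there are thus at most about $K^{d+3}$ of them. On the other hand, one biased orbit along $j^{1+\gamma}$, $j\asymp N$, yields about $N$ biased arithmetic progressions, and a set of lattices of positive measure yields about $T^d$ biased orbits. With $K=N^\gamma$ and $T=NK$, this gives the thresholds $1/3$ and $d/3$.

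For blocks, this argument only gives invariance under the diagonal flow. To obtain independence we must exclude the algebraic joinings. We do so with a weighted form of the count, which applies to rare events.

\subsection{Connection to existing methods.}
The use of shearing to produce invariance is due to Ratner \cite{R1}, and our treatment of joinings is modelled on the linearization method of Dani and Margulis \cite{DM}. Selecting scales by entropy is familiar from fractal geometry; see \cite{HS}. For $d=0$ our count is a qualitative relative of Wolff's local smoothing inequality \cite{Wo}. The approximation of $j^{1+\gamma}$ by progressions comes from \cite{V}, and fractional linear changes of time appear in \cite{SU,KR}.

For polynomial times, Bourgain's theorem \cite{B} treats almost every point, and Katz \cite{Ka} bounds the dimension of the exceptional set of points. On noncompact quotients, Kanigowski and Radziwi{\l}{\l} \cite{KR} prove that nonperiodic orbits are dense along $j^{1+\gamma}$ for $0<\gamma<1$. The closest analogues of complete equidistribution that we know concern the Thue--Morse sequence \cite{MS,DMR}.

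\subsection{Structure of paper.}
Sec.~\ref{sec:count} counts biased orbits and Sec.~\ref{sec:blocks} treats blocks. The theorems are stated and proved in Sec.~\ref{sec:main}. The shearing estimate used throughout is stated in Sec.~\ref{sec:notn} and proved in Sec.~\ref{sec:background}.

\section{Notation.}\label{sec:notn}
\subsection{General notation.}
Put
$$n(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\quad \bar n(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix},$$
so that $a(y)n(t)a(y)^{-1}=n(yt)$. The group acts on the right, and diagonally on products; $g\cdot f(z)=f(zg)$. A set is \emph{$R$-separated} if its distinct points are at distance at least $R$. A sequence $0\leq t_1<t_2<\cdots$ has \emph{order $\gamma$} if $t_{j+1}-t_j\asymp j^\gamma$. By Furstenberg's theorem \cite{F}, $\mu$ is the only $n(\R)$-invariant probability measure on $X$; in particular no horocycle is periodic.

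\subsection{Families of lattices.}
Let $\Omega\subset\R^d$ be an open cube, $d\geq0$. A \emph{family} consists of isomorphisms $\rho_\tau$ from a fixed group $\Lambda$ onto cocompact lattices $\Gamma_\tau\subset G$, depending smoothly on $\tau\in\Omega$. We require that, for every $\tau$ and every nonzero $\xi\in\R^d$, the cocycle
\begin{equation}\label{eq:cocycle}
c_\xi(\lambda)=(\partial_\xi\rho_\tau(\lambda))\rho_\tau(\lambda)^{-1}
\end{equation}
is not of the form $Y-\Ad(\rho_\tau(\lambda))Y$ with $Y\in\mathfrak g=\mathfrak{sl}_2(\R)$.

A single lattice is a family with $d=0$. The Teichm\"uller space $\mathcal T_g$ is covered by countably many families with $d=6g-6$, since its tangent space is $H^1(\Lambda,\mathfrak g)$ \cite{Go}. Here $\Gamma_\tau$ is the preimage in $G$ of the Fuchsian group.

By Weil's theorem \cite{We}, the action $\lambda(\tau,g)=(\tau,\rho_\tau(\lambda)g)$ on $\Omega\times G$ is proper, and so is the projection $\pi$ from the quotient manifold $\X$ to $\Omega$. Its fibres are $X_\tau=\Gamma_\tau\backslash G$, with measures $\mu_\tau$. Fix a Riemannian metric on $\X$ and a compact cube $\Omega_0\subset\Omega$, and put $\X_0=\pi^{-1}(\Omega_0)$. All constants may depend on these choices.

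\subsection{Metrics attached to intervals.}
For $I=[t_I,t_I+L)$ with $L\geq1$, define a metric on $\X_0$ by
$$D_I(p,p')=L\cdot\dist\big(pn(t_I)a(L),\,p'n(t_I)a(L)\big).$$
Write $D_L=D_{[0,L)}$, so that $D_I(p,p')=D_L(pn(t_I),p'n(t_I))$.
\begin{enumerate}
\item[(D1)] There is $A\geq2$ with $D_I\leq AD_{I'}$ whenever $I'$ is a half of $I$.
\item[(D2)] A set of $D_I$-diameter $\leq R$ is a union of $O_{R,R'}(1)$ sets of diameter $\leq R'$. A $1$-separated set has $O(L^{d+3})$ points. Also $|\pi p-\pi p'|\ll D_I(p,p')/L$.
\item[(D3)] $D_L(z,zn(w))\ll|w|$, and $D_L(z,zn(w))\gg_B|w|$ for $|w|\leq B$.
\item[(D4)] $\dist(zn(u),z'n(u))\ll_BD_L(z,z')$ for $|u|\leq BL$. For $Q\geq1$ we have $D_L\ll D_{QL}\ll Q^2D_L$.
\end{enumerate}
The first three properties follow from compactness and the absence of periodic horocycles. Property (D4) and the next Lemma are proved in Sec.~\ref{sec:background}.

\begin{lem}\label{lem:shear}
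There are $c_0,c_1>0$ with the following property. If $0<R=D_I(p,p')\leq c_1L$, there is a continuous $w:\bar I\to\R$ with $c_0R\leq\max|w|\ll R$ such that
\begin{equation}\label{eq:shear}
D_K\big(p'n(t),\,pn(t+w(t))\big)\ll R(1+R)^2\,\frac KL\log\frac{2L}K\qquad(t\in\bar I,\ 1\leq K\leq L).
\end{equation}
The functions $s\mapsto w(t_I+sL)/R$ form an equicontinuous family on $[0,1]$.
\end{lem}

\section{Counting biased orbits.}\label{sec:count}
\subsection{The weighted count.}
Let $T=2^\ell K_0$ with $K_0\geq1$. The intervals of \emph{level $j$} are the $2^j$ equal half-open parts of $[0,T)$, and $I_j(t)$ is the one containing $t$. Let $\sigma$ be a finitely supported probability measure on $[0,T)$. Let $\Y\subset\X_0$ be $G$-invariant, let $\Sh\subset[1,\infty)$ be finite and nonempty, and let $\delta>0$. For each $t$ in the support of $\sigma$, suppose given $\phi_t,\psi_t,\chi_t:\Y\to[0,1]$ such that
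\begin{gather}
\phi_t(z')\leq\psi_t(z)\quad\text{whenever }D_{K_0}(z,z')\leq\delta,\label{eq:thick}\\
|\Sh|^{-1}\sum_{s\in\Sh}\psi_t(zn(\pm s))\leq\chi_t(z)\quad\text{for each choice of sign.}\label{eq:avg}
\end{gather}
For $p\in\Y$ define measures on $[0,T)$ by
$$d\alpha_p=\phi_t(pn(t))\,d\sigma,\quad d\beta_{p,s}=\psi_t(pn(t+s))\,d\sigma,\quad d\lambda_p=(\phi_t+\chi_t)(pn(t))\,d\sigma.$$
Say that $p$ is \emph{$\eps$-biased on $I$} if $\alpha_p(I)\geq(\frac12+\eps)\lambda_p(I)>0$.

\begin{prop}\label{prop:count}
Given $\Sh$ and $\delta,\eps,\eta>0$, there are $\kappa>0$ and $\ell_0$ with the following property. Suppose $\ell\geq\ell_0$ and $\sigma(I)\leq2^{(\kappa-1)\ell}$ for all $I$ of level $\ell$. Let $\PP\subset\Y$ be $1$-separated for $D_T$. Suppose that every $p\in\PP$ is $\eps$-biased on $[0,T)$, and that $\alpha_p$ has mass at least $2^{-\kappa\ell}$.

Then there are an interval $I$ of level $\ell$ and a set $\PP'\subset\PP$, which is $1$-separated for $D_I$ and whose points are $\eps/2$-biased on $I$, such that
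$$|\PP|\leq2^{\eta\ell}|\PP'|\ll2^{\eta\ell}K_0^{d+3}.$$
\end{prop}

\begin{proof}
Constants in this proof may depend on $\Sh,\delta,\eps$. Fix $R\geq1$ with $c_0R\geq\max\Sh$. We will choose a small $\delta_0\leq1$ and then a large integer $r$. Call an interval $I$ of level $j$ \emph{regular for $p$} if $j\leq\ell-r$ and
\begin{equation}\label{eq:regular}
|2^r\theta(I')-\theta(I)|\leq\tfrac\eps4\lambda_p(I)
\end{equation}
for all $I'\subset I$ of level $j+r$ and all $\theta\in\{\alpha_p\}\cup\{\beta_{p,\pm s}:s\in\Sh\}$.

\emph{Step 1: biased orbits do not separate on regular intervals.} Suppose that $I$ is regular for $p$ and $p'$, that both are $\eps/2$-biased on $I$, and that $D_{K_0}(pn(t_0),p'n(t_0))\leq\delta_0$ for some $t_0\in I$. We claim that
\begin{equation}\label{eq:gap}
D_I(p,p')\notin(R,AR].
\end{equation}
Suppose otherwise. By symmetry we may assume $\lambda_{p'}(I)\geq\lambda_p(I)$. Since $|I|\geq2^rK_0$, for large $r$ Lem.~\ref{lem:shear} applies, and the error in \eqref{eq:shear} with $K=K_0$ is at most $\min(\delta_0,\delta/2)$. Thus $D_{K_0}(pn(t_0),pn(t_0+w(t_0)))\leq2\delta_0$. As $|w|\ll AR$, property (D3) gives $|w(t_0)|<1$ if $\delta_0$ is small. But $\max|w|\geq\max\Sh$, so $w$ takes all values in $\Sh$ or all values in $-\Sh$.

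Let $s$ be one of these values. Choose one of the $2^r$ parts $I'$ of $I$ whose closure contains a point where $w=s$. By equicontinuity and (D3), for large $r$ we have $D_{K_0}(p'n(t),pn(t+s))\leq\delta$ throughout $I'$. So $\alpha_{p'}(I')\leq\beta_{p,s}(I')$ by \eqref{eq:thick}, and \eqref{eq:regular} gives
$$\alpha_{p'}(I)\leq\beta_{p,s}(I)+\tfrac\eps2\lambda_{p'}(I).$$
By \eqref{eq:avg}, the average of $\beta_{p,s}(I)$ over $s$ is at most $\lambda_p(I)-\alpha_p(I)\leq\frac{1-\eps}2\lambda_p(I)$. Hence $\alpha_{p'}(I)\leq\frac12\lambda_{p'}(I)$, a contradiction.

\emph{Step 2: most levels are regular.} Fix $p\in\PP$. Choose $t$ at random according to the probability measure $\mathbb P_p$ proportional to $\lambda_p$. Note that $\mathbb P_p\leq2^{1+\kappa\ell}\sigma$. For each $\theta$ in \eqref{eq:regular}, the ratios $Z^\theta_j=\theta(I_j(t))/\lambda_p(I_j(t))$ form a martingale, bounded by $|\Sh|$.

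Call $I$ \emph{flat} if $|2^r\lambda_p(I')/\lambda_p(I)-1|\leq\eps/(8|\Sh|)$ for each of its $2^r$ parts $I'$. Let $j-e_j$ be the entropy, in bits, of the partition of level $j$. Then $e_j$ is nondecreasing, $e_0=0$, and $e_\ell\leq1+2\kappa\ell$. Since only the uniform distribution has maximal entropy,
$$e_{j+r}-e_j\gg\mathbb P_p(I_j(t)\text{ is not flat}).$$
So the expected number of $j\leq\ell-r$ with $I_j(t)$ not flat is $O(1+\kappa\ell)$.

Suppose $j\leq\ell-r$ and $I_j(t)$ is flat but not regular. Then, for some $\theta$, we have $|Z^\theta_{j+r}-Z^\theta_j|\geq\eps/8$ with conditional probability at least $2^{-r-1}$. Orthogonality of martingale increments gives $\sum_j\mathbb E|Z^\theta_{j+r}-Z^\theta_j|^2\leq r|\Sh|^2$, so the expected number of such $j$ is $O(1)$.

Let $J(p,t)$ be the set of $j\leq\ell$ for which $I_j(t)$ is not regular for $p$. By Markov's inequality there is $m\ll1+\kappa\ell$ such that $|J(p,t)|\leq m$ with probability at least $1-\eps/2$.

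The martingale $Z_j^{\alpha_p}$ is at most $1$ and starts at $\frac12+\eps$ or above. Stop it when it first falls below $\frac12+\frac\eps2$. Comparing expectations shows that, with probability at least $\eps$, it never does so. Call $t$ \emph{good for $p$} if $|J(p,t)|\leq m$ and $p$ is $\eps/2$-biased on every $I_j(t)$. We have shown that the good $t$ have $\sigma$-measure at least $\eps2^{-2-\kappa\ell}$.

\emph{Step 3: counting.} By Fubini's theorem, some $t$ is good for a proportion $\eps2^{-2-\kappa\ell}$ of $\PP$. Write $I_j=I_j(t)$. Among these points, choose a largest subset $\PP_1$ on which $J(p,t)$ takes a constant value $J$.

Let $\mathcal C\subset\PP_1$ have $D_{I_\ell}$-diameter at most $\delta_0$. For $j=\ell-1,\dots,0$ we shrink $\mathcal C$ so that its $D_{I_j}$-diameter is at most $R$. When we reach level $j$, this diameter is at most $AR$ by (D1). If $j\notin J$, it is already at most $R$, by \eqref{eq:gap} with $t_0$ the left endpoint of $I_\ell$. If $j\in J$, we use (D2) and keep a proportion $\gg1$ of the points. At level $0$ only $O(1)$ points remain, since $\PP$ is $1$-separated. Hence $|\mathcal C|\leq C^{m+1}$ for a constant $C$.

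Let $\PP'$ be a maximal $1$-separated subset of $\PP_1$ for $D_{I_\ell}$. By (D2),
$$|\PP|\ll2^{\kappa\ell}\,C^{m}\sum_{i\leq m}\binom{\ell+1}i\,|\PP'|.$$
This gives the claim when $\kappa$ is small and $\ell$ is large.
\end{proof}

\subsection{Continuous test functions.}
Choose a countable set of smooth real functions $F_1$, closed under negation and dense in the ball of radius $1/2$ of $C(\X_0^k,\R)$. Let $\FF_k$ consist of the functions $F_1-n(s)\cdot F_1$ with $s\geq1$ rational. A probability measure $\nu$ with $\nu(F)\leq0$ for all $F\in\FF_k$ is $n(\R)$-invariant.

\begin{cor}\label{cor:count}
Fix $F\in\FF_k$, $B>0$ and $0<\eps\leq1$. Let $f_t(z)=F(zn(u_{t,1}),\dots,zn(u_{t,k}))$, where $|u_{t,i}|\leq BK_0$. Then Prop.~\ref{prop:count} holds with the hypotheses on $p\in\PP$ replaced by $\int f_t(pn(t))\,d\sigma\geq\eps$, and the conclusion on $p\in\PP'$ replaced by $\int_If_t(pn(t))\,d\sigma>\frac\eps2\sigma(I)$.
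\end{cor}

\begin{proof}
Take $\phi_t=(1+f_t)/4$, $\psi_t=\phi_t+\eps/16$ and $\chi_t=(1+\eps/2)/4$. Then \eqref{eq:thick} holds for small $\delta$, by (D4). If $F=F_1-n(s)\cdot F_1$, then \eqref{eq:avg} holds by telescoping, with $\Sh=\{s,2s,\dots,Ws\}$ and $W\geq4/\eps$. The hypothesis makes $p$ an $\eps/14$-biased point, and any positive bias on $I$ gives the conclusion.
\end{proof}

\section{Blocks of consecutive terms.}\label{sec:blocks}
Fix $\gamma,\eta>0$ and $k\geq1$. For each large $N$ put $K=N^\gamma$. Suppose given an integer $M\in[N^{1/3},N]$, times $0\leq t_0<\dots<t_{M+k}$ with $t_{m+1}-t_m\asymp K$, and $T\asymp KM$ with $T>t_{M-1}$. Put
$$\nu_{N,p}=\frac1M\sum_{0\leq m<M}\delta_{(pn(t_m),\dots,pn(t_{m+k-1}))}.$$
A \emph{test} assigns a set $\BB_{N,Q}\subset\X_0$ to each large $N$ and each power of two $1\leq Q\leq K$. A point \emph{passes} the test at stage $N$ if it lies in none of these sets.

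\begin{prop}\label{prop:blocks}
There is a countable collection of tests with the following properties.
\begin{enumerate}
\item For each test and all large $N$, a subset of $\BB_{N,Q}$ that is $Q$-separated for $D_T$ has at most $N^\eta(K/Q)^{d+3}$ points.
\item Let $\tau\in\Omega_0$, and let $p_N\in X_\tau$ be defined for infinitely many $N$. If each test is passed by $p_N$ at stage $N$ for all large such $N$, then $\nu_{N,p_N}\to\mu_\tau^k$.
\end{enumerate}
\end{prop}

\subsection{Algebraic joinings.}
Suppose $\beta\in G$ commensurates $\Gamma_\tau$. There are then a subgroup $\Lambda_1\subset\Lambda$ of finite index and a homomorphism $\iota:\Lambda_1\to\Lambda$ with
\begin{equation}\label{eq:comm}
\beta\rho_\tau(\lambda)\beta^{-1}=\rho_\tau(\iota\lambda)\qquad(\lambda\in\Lambda_1).
\end{equation}
There are countably many pairs $(\Lambda_1,\iota)$. The relation determines $\beta$ up to sign, because it prescribes the images of three distinct attracting fixed points of hyperbolic elements. These points and their images move smoothly with $\tau$ and remain distinct. So $\beta=\beta(\tau)$ for one of countably many smooth maps $\Omega\to G$.

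Fix such data. Let $\Y$ be the compact part of $\X_0$ over which \eqref{eq:comm} holds with $\beta=\beta(\tau)$. For $z=\Gamma_\tau g$ and $z^*=\Gamma_\tau g^*$ in $\Y$, put
$$\HH(z,z^*)=g^{-1}\,\Gamma_\tau\beta(\tau)\Gamma_\tau\,g^*.$$
Then $\HH(zg_1,z^*g_2)=g_1^{-1}\HH(z,z^*)g_2$. The double coset is the union of the cosets $\Gamma_\tau\beta(\tau)\rho_\tau(\lambda)$, for $\lambda$ in the finite set $\Lambda_1\backslash\Lambda$. This has three consequences.
\begin{enumerate}
\item[(H1)] For each $B$, some neighbourhood of $n([-B,B])$ contains at most $[\Lambda:\Lambda_1]$ elements of every $\HH(z,z^*)$. Indeed $zh$ depends only on the coset from which $h$ comes, and $h\mapsto zh$ is injective near $n([-B,B])$, uniformly in $z$.
\item[(H2)] If two pairs are at a small distance $\zeta$, each element near $1$ of one set $\HH$ is within $O(\zeta)$ of an element of the other. Indeed, taking lifts in a compact set, properness shows that such elements are given by finitely many smooth expressions in $(\tau,g,g^*)$.
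\item[(H3)] For fixed $\tau$, some neighbourhood of $1$ contains no element $h\neq1$ of any $\HH(z,z)$. Indeed the double coset is closed and discrete, and $X_\tau$ is compact.
\end{enumerate}

We use Ratner's classification of joinings \cite{R1,R2} in the following form. \emph{Let $\nu\neq\mu_\tau^k$ be an ergodic $n(\R)$-invariant probability measure on $X_\tau^k$. Then there are $i<i'$, $s\in\R$ and $\beta$ as above such that $n(s)\in\HH(z_i,z_{i'})$ for $\nu$-almost every point.} To derive this from \cite{R2}, note that $\nu$ is homogeneous under a connected group whose Lie algebra is proper in $\mathfrak g^k$ and surjects onto each factor. Since $\mathfrak g$ is simple, its projection to some pair of factors is the graph of an automorphism. This automorphism fixes the generator of $n(t)$, so it is conjugation by an element of $n(\R)$. The orbit of the graph has finite volume, which gives commensurability.

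\subsection{Proof of Prop.~\ref{prop:blocks}.}
\emph{Tests of invariance.} For $F\in\FF_k$ and rational $\eps\in(0,1]$, let $\BB_{N,1}=\{p:\nu_{N,p}(F)\geq\eps\}$, and let the other sets be empty. Assertion (1) follows from Cor.~\ref{cor:count}, with $K_0\asymp K$ and $\sigma$ uniform on $t_0,\dots,t_{M-1}$.

\emph{Tests of independence.} Fix $0<\theta<1/2$ with $K^{4\theta(d+3)}\leq N^{\min(\eta/2,1/4)}$. There is one test for each choice of the data defining $\HH$ and of integers $1\leq i<k$, $S\geq1$, $W\geq2$. Put
$$\zeta_Q=S/Q\quad(Q\leq K^\theta),\qquad\zeta_Q=Q^{-\theta}\quad(K^\theta<Q\leq K).$$
For large $N$ we have $\zeta_Q\geq\max(S/Q,K^{-\theta})$ and $\zeta_{2Q}\geq\zeta_Q/2$. To $h\in G$ attach the polynomial
$$P_{h,Q}(s)=\zeta_Q^{-1}\big(h_{12}/Q+(h_{11}-h_{22})s-Qh_{21}s^2\big).$$
This is a constant multiple of the upper right entry of $n(-Qs)hn(Qs)$. Replacing $h$ by $n(-Qs_0)hn(Qs_0)$ therefore translates it by $s_0$. Let $\|P\|$ denote the largest absolute value of a \emph{nonconstant} coefficient of $P$. Say that $h$ has \emph{type $(u,v,v')$ at $Q$} if
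$$\operatorname{tr}h>0,\qquad|P_{h,Q}(0)|\leq u,\qquad v\leq\|P_{h,Q}\|\leq v'.$$

Write $u_m=t_{m+i}-t_m$ and $\HH_m(z)=\HH(z,zn(u_m))$. Define, for $z\in\Y$:
\begin{itemize}
\item $\phi_{m,Q}(z)=1$ if $\HH_m(z)$ has an element of type $(2,1,4)$, and $0$ otherwise;
\item $\psi_{m,Q}(z)$ in the same way, with type $(3,\frac12,5)$;
\item $\chi_{m,Q}(z)=\min(1,100\,r_{m,Q}(z)/W)$, where $r_{m,Q}(z)$ is the number of elements of type $(13W^2,\frac1{6W},15W)$.
\end{itemize}
Let $Q_0$ be a large power of two, depending on the test. For $Q<Q_0$ let $\BB_{N,Q}$ be empty. For $Q\geq Q_0$ let it be the set of $p\in\Y$ with
\begin{equation}\label{eq:test}
\frac1M\sum_{m<M}\phi_{m,Q}(pn(t_m))\geq\frac3M\sum_{m<M}\chi_{m,Q}(pn(t_m))+\frac1{\log^2N}.
\end{equation}

\emph{Proof of (1) for these tests.} We apply Prop.~\ref{prop:count} to the points $pa(Q)$, the uniform measure on the times $t_m/Q\in[0,T/Q)$, and the three functions evaluated at $z=ya(Q)^{-1}$. Take $\Sh=\{1,\dots,W\}$ and $K_0\asymp K^{1+4\theta}/Q$, so that $N^{1/4}\ll2^\ell\ll N$. We have $D_{T/Q}(pa(Q),p'a(Q))=D_T(p,p')/Q$. By \eqref{eq:test}, the points are $\frac14$-biased, with mass at least $\log^{-2}N$. So (1) follows once we check \eqref{eq:thick} and \eqref{eq:avg}.

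For \eqref{eq:avg}, suppose $\psi_{m,Q}(zn(Qs))=1$ for an integer $|s|\leq W$. Then some $h\in\HH_m(z)$ of positive trace has a polynomial $P=P_{h,Q}$ with $|P(s)|\leq3$ and $\frac12\leq\|P(s+\cdot)\|\leq5$. Translating back shows that $h$ is counted by $r_{m,Q}(z)$. Moreover, every $s'$ with $|P(s')|\leq3$ lies within $24$ of a root of $P-P(s)$. So each $h$ accounts for fewer than $100$ integers $s$, as required.

For \eqref{eq:thick}, suppose $D_{K_0}(y,y')\leq\delta$. Lem.~\ref{lem:shear} gives $|w|\ll\delta$ with $D_{K/Q}(y',yn(w))\ll K^{-2\theta}$. By (D4), the pair $(y',y'n(u_m/Q))$ is within $O(K^{-2\theta})$ of $(y,yn(u_m/Q))\,n(w)$. Let $h'\in\HH_m(y'a(Q)^{-1})$ have type $(2,1,4)$. Its conjugate $a(Q)^{-1}h'a(Q)=1+O(\zeta_Q)$ lies in $\HH(y',y'n(u_m/Q))$. Apply (H2), and undo the conjugations by $n(w)$ and $a(Q)$. We obtain $h\in\HH_m(ya(Q)^{-1})$, of positive trace, whose polynomial has coefficients within
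$$O(\delta+K^{-2\theta}/\zeta_Q)=O(\delta+K^{-\theta})$$
of those of $P_{h',Q}$. For small $\delta$ and large $N$, it has type $(3,\frac12,5)$.

\emph{A bound for the overlaps.} We claim that, for large $N$,
\begin{equation}\label{eq:overlap}
\sum_{Q_0\leq Q\leq K}r_{m,Q}(z)\ll\log W,
\end{equation}
with a constant independent of $W$. In each of the two ranges defining $\zeta_Q$, doubling $Q$ multiplies $\|P_{h,Q}\|$ by at least $2^\theta$. So each $h$ is counted $O(\log W)$ times, and it remains to bound the number of $h$ that occur.

Those counted at some $Q\leq K^\theta$ have $|h_{12}|\leq13SW^2$ and $|h_{11}-h_{22}|,|h_{21}|\leq15SW/Q_0$. As their trace is positive, (H1) applies to them if $Q_0$ is large. If $h$ is counted at $Q>K^\theta$, then $a(Q')^{-1}ha(Q')=1+o(1)$ for all $Q'$ within a factor $K^{\theta^2/2}$ of $Q$. By (H1), each $Q'$ accounts for at most $[\Lambda:\Lambda_1]$ elements, and $O(\theta^{-2})$ values of $Q'$ suffice. This proves \eqref{eq:overlap}.

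\emph{Proof of (2).} Let $\nu$ be a limit point of $\nu_{N,p_N}$, and pass to the corresponding subsequence. The tests of invariance show that $\nu$ is $n(\R)$-invariant. Its marginal on two coordinates depends only on the difference of their indices. Suppose $\nu\neq\mu_\tau^k$. Apply Ratner's theorem to the ergodic components. By countability, there are $\HH$, $i$, $S$ and $\omega>0$ with the following property. For each open neighbourhood $\mathcal U$ of $n([-S,S])$ and all large $N$, at least $\omega M$ of the sets $\HH_m(p_Nn(t_m))$ meet $\mathcal U$. Fix a large $W$, hence $Q_0$, and then a small $\mathcal U$.

Let $h\in\HH_m(z)\cap\mathcal U$ with $z\in X_\tau$. Then $|h_{21}|\gg1/K$. Indeed, for a large constant $B$, the element
$$a(Bu_m)^{-1}\,hn(-u_m)\,a(Bu_m)=\begin{pmatrix}h_{11}&(h_{12}/u_m-h_{11})/B\\Bu_mh_{21}&h_{22}-u_mh_{21}\end{pmatrix}$$
is different from $1$ and lies in a set $\HH(z',z')$. It would violate (H3) if $Kh_{21}$ were small enough.

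Thus $\|P_{h,Q}\|$ is less than $1$ at $Q=Q_0$ and exceeds $1$ at the largest $Q\leq K$. It grows by a factor at most $4$ when $Q$ doubles. Also $|P_{h,Q}(0)|\leq|h_{12}|/S\leq2$. So $h$ has type $(2,1,4)$ at some $Q\geq Q_0$. Since \eqref{eq:test} fails for $p_N$ and every such $Q$, summing over $Q$ and using \eqref{eq:overlap} gives
$$\omega\ll\frac{\log W}W+\frac1{\log N}.$$
This is false for large $W$ and $N$. \qed

\section{Sparse subsets of horocycles.}\label{sec:main}
\subsection{Every lattice.}
\begin{thm}\label{thm:every}
Let $\Gamma\subset G$ be a cocompact lattice. There is $\delta_\Gamma>0$ such that, for every $x\in\Gamma\backslash G$, the sequence $xn(j^{1+\gamma})$ is
\begin{enumerate}
\item completely equidistributed if $0<\gamma<1/3$;
\item equidistributed if $0<\gamma<1/3+\delta_\Gamma$.
\end{enumerate}
\end{thm}

\begin{proof}
We have $d=0$ and may assume $\gamma<1/2$. Put $c=1+\gamma$ and $z_j=xn(j^c)$. It suffices to treat averages over $N\leq j<2N$. Take $K=N^\gamma$, $M=\lfloor\sqrt N\rfloor$, $t_m=Km$ and $T=KM$. Define
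$$p_j=z_j\,a(y_j)\bar n(r_j),\qquad y_j=cj^\gamma/K\in[1,3],\qquad r_j=-\gamma/(2jK).$$
For $0\leq m\leq M+k$, Taylor's formula gives
$$(j+m)^c=j^c+\frac{y_jKm}{1+r_jKm}+O(N^{\gamma-1/2}).$$
Combine this with the identity
$$\bar n(r)n(t)=n\Big(\frac t{1+rt}\Big)\begin{pmatrix}(1+rt)^{-1}&0\\r&1+rt\end{pmatrix}.$$
We find that, uniformly in $j$ and $m$,
\begin{equation}\label{eq:approx}
\dist\big(p_jn(Km),\,z_{j+m}a(y_j)\big)\to0.
\end{equation}

We claim that, for each $j'$, only $O(1)$ indices $j$ satisfy $D_T(p_j,p_{j'})\leq K$. For such $j$ we have $p_{j'}a(T)=p_ja(T)(1+O(1/M))$. Hence $z_{j'}=z_jh$, where $h_{11},h_{22}\asymp1$, $|h_{12}|\ll K$ and $|h_{21}|\ll N^{-c}$. The element $g=n(j^c)hn(-j'^c)$ fixes $x$. Its conjugate $a(N^c)^{-1}ga(N^c)$ is bounded and fixes $xa(N^c)$, so there are $O(1)$ possibilities for $g$. As a fractional linear map, $g$ sends $j'^c$ to $j^c+O(K)$. This leaves $O(1)$ values of $j$.

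Thus every set of indices has a subset of proportion $\gg1$ whose points $p_j$ are distinct and $K$-separated. Suppose $\gamma<1/3$, and take $\eta<1-3\gamma$ in Prop.~\ref{prop:blocks}. Each test is failed by $p_j$ for only $O(N^\eta K^3)=o(N)$ indices. Since there are countably many tests, we can discard $o(N)$ indices at each stage so that each test is eventually passed by all remaining $p_j$. By Prop.~\ref{prop:blocks}(2), $\nu_{N,p_j}\to\mu^k$ uniformly over the remaining $j$.

Let $F\in C(X^k)$. The functions $a(y)^{-1}\cdot F$, $1\leq y\leq3$, form a compact set and have the same integral. By \eqref{eq:approx},
$$\frac1N\sum_{N\leq j<2N}F(z_j,\dots,z_{j+k-1})=\frac1N\sum_{N\leq j<2N}\nu_{N,p_j}(a(y_j)^{-1}\cdot F)+o(1)\to\mu^k(F).$$
This proves (1).

For (2) take $k=1$. By unique ergodicity only the tests of invariance are needed, so it suffices to improve the count for them. We use quantitative multiple mixing \cite[Thm.~1.1]{BEG}. It provides $b=b(\Gamma)\in(0,1/4]$ such that, for fixed smooth $f_1,\dots,f_l$ with $l\leq8$ and any $K$-separated times $u_1,\dots,u_l$,
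$$\int_X\prod_in(u_i)\cdot f_i\,d\mu=\prod_i\mu(f_i)+O(K^{-4b}).$$
Let $f\in\FF_1$, and let $\PP$ be $1$-separated for $D_T$, with $\nu_{N,p}(f)\geq\eps$ on $\PP$. Apply Cor.~\ref{cor:count} with $K_0\asymp K^{1+b}$. The interval $I$ it provides contains $\asymp K^b$ of the times $Km$. Let $\Phi(p)$ be the average of $f(pn(Km))$ over these times.

Expand $\Phi^8$. Since $\mu(f)=0$, a term in which some time occurs exactly once has integral $O(K^{-4b})$. The other terms form a proportion $O(K^{-4b})$ of the total. So $\int\Phi^8d\mu\ll K^{-4b}$. On the other hand, $\Phi>\eps/2$ on $\PP'$, and $\Phi$ is $O(1)$-Lipschitz for $D_I$ by (D4). So $\int\Phi^8d\mu\gg|\PP'|K_0^{-3}$. It follows that $|\PP|\ll N^\eta K^{3-b}$, and the preceding argument applies whenever $\gamma<1/(3-b)$.
\end{proof}

\subsection{Almost every lattice.}
\begin{thm}\label{thm:ae}
Let $g\geq2$, and let $(t_j)$ have order $\gamma$ with $0<\gamma<2g-2$. For almost every $\tau\in\mathcal T_g$, the sequence $xn(t_j)$ is completely equidistributed for every $x\in X_\tau$. The exceptional set of $\tau$ has Hausdorff dimension at most
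$$(6g-3)\frac\gamma{1+\gamma}<6g-6.$$
\end{thm}

Besides $j^{1+\gamma}$, this covers polynomials of degree $2,\dots,2g-2$ with positive leading coefficient. The exceptional set depends on the sequence.

\begin{proof}
Work in one family, with $d=6g-6$. Apply Prop.~\ref{prop:blocks} to the times $t_N,t_{N+1},\dots$, with $M=N$ and $T\asymp N^{1+\gamma}$. By (D2), $\pi(\BB_{N,Q})$ is covered by $N^\eta(K/Q)^{d+3}$ balls of radius $O(Q/T)$. Let $(d+3)\gamma/(1+\gamma)<s\leq d$. For each test, the sum of the $s$th powers of these radii, over all $Q$, is
$$\ll N^\eta K^{d+3}T^{-s}\ll N^{-\eta},$$
provided $\eta$ is small. This is summable along $N_r=\lfloor e^{\sqrt r}\rfloor$. So, for $\tau$ outside a set of $s$-dimensional Hausdorff measure zero, each test is passed at all large stages $N_r$ by all points of $X_\tau$. For such $\tau$ we have $\nu_{N_r,x}\to\mu_\tau^k$ for every $x$. Since $N_{r+1}/N_r\to1$, the convergence holds along all $N$. Take the union of the exceptional sets over $k$ and over countably many cubes $\Omega_0$.
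\end{proof}

\subsection{Arbitrary exponents.}
\begin{thm}\label{thm:all}
Let $g\geq2$, and let $(t_j)$ have any order $\gamma>0$. For almost every $\tau\in\mathcal T_g$ and every $x\in X_\tau$, there is a set $\mathcal N\subset\mathbb N$ of lower logarithmic density at least $1-3/(6g-5)$ such that
$$\frac1N\sum_{j\leq N}\delta_{xn(t_j)}\to\mu_\tau\qquad(N\to\infty,\ N\in\mathcal N).$$
\end{thm}

\begin{proof}
Put $c=1+\gamma$ and $d=6g-6$. Fix a finite set $\FF\subset\FF_1$ and $\eps>0$. Call an integer $\ell$ \emph{bad for $p$} if $\frac1N\sum_{j\leq N}f(pn(t_j))\geq3\eps$ for some $f\in\FF$ and some $N\in(2^{\ell-1},2^\ell]$. Put $T_\ell=C2^{c\ell}$, with $C\geq1$ so large that $T_\ell>t_{2^\ell}$. An \emph{$\ell$-cell} is a subset of $\X_0$ of $D_{T_\ell}$-diameter at most $2$.

Let $\mathcal C$ be an $\ell'$-cell, where $\ell'<\ell$, and put $Q=T_\ell/T_{\ell'}$. We make two claims.
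\begin{enumerate}
\item[(a)] $\mathcal C$ is covered by $O(Q^{d+3})$ $\ell$-cells.
\item[(b)] Let $\eta>0$. If $\ell$ is large and $Q^7\leq2^\ell$, the points of $\mathcal C$ for which $\ell$ is bad are covered by $O(2^{\eta\ell}Q^2)$ $\ell$-cells.
\end{enumerate}
Claim (a) is a comparison of volumes. The measure $d\tau\,dg$ is $G$-invariant, so a $D_L$-ball of fixed radius has volume $\asymp L^{-d-3}$; and $D_{T_{\ell'}}\ll D_{T_\ell}$ by (D4).

For (b), let $\sigma_N$ be uniform on the $t_j$ with $N/\log N<j\leq N$. If $\ell$ is bad for $p$, then $\int f(pn(t))\,d\sigma_N\geq\eps$ for one of $O(1)$ pairs $(f,N)$ with $N\asymp2^\ell$, chosen independently of $p$. Fix such a pair, and a $1$-separated set $\PP\subset\mathcal C$ of points satisfying this inequality. Intervals of length $K_0=2^{-\ell}T_\ell$ have $\sigma_N$-measure $O(\ell^\gamma2^{-\ell})$, so Cor.~\ref{cor:count} provides $I$ and $\PP'$. By (D4), $\mathcal C$ has $D_{T_\ell}$-diameter $O(Q^2)$. Fix $p\in\PP'$. By Lem.~\ref{lem:shear}, all points of $\PP'n(t_I)$ lie within $D_{K_0}$-distance $O(Q^6\ell2^{-\ell})=O(1)$ of an arc $\{pn(t_I+w):|w|\ll Q^2\}$. So $|\PP'|\ll Q^2$ by (D2) and (D3), which proves (b).

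Fix $\theta\in(3/(d+1),1)$ and a large integer $b$. Let $E_m$ be the set of $p$ for which at least $\theta m$ of the integers $1\leq\ell\leq m$ are bad. Put $u=\lceil m/b\rceil$ and $Q=2^{cu}$. If $m$ is large and $p\in E_m$, one of the progressions
$$\ell_i=v+iu\quad(0\leq i<b),\qquad1\leq v\leq u,$$
has at least $\theta b-1$ bad terms. There are at most $u2^b$ choices for the progression and its set of bad terms; fix one.

Let $i_0=\lceil7c\rceil$. Cover $\X_0$ by $O(Q^{(i_0+1)(d+3)})$ $\ell_{i_0}$-cells. For $i>i_0$ refine the cover, using (b) at the bad terms and (a) at the others. We end with
$$\ll2^{2\eta bm}\,Q^{(d+3)b-(d+1)(\theta b-i_0-2)}$$
cells, whose projections to $\Omega_0$ have diameter $O(Q^{1-b})$. Thus $\pi(E_m)$ has outer measure
$$\ll m\,2^{2\eta bm}\,Q^{(3-(d+1)\theta)b+C'},$$
where $C'$ depends only on $c$ and $d$. Choose $b$ so that the exponent of $Q$ is at most $-1$, and then $\eta<1/(4b^2)$. As $Q\geq2^{m/b}$, the bound is summable in $m$. By the Borel--Cantelli lemma, for almost every $\tau$ and all $x\in X_\tau$ the bad integers have upper density at most $\theta$. Let $\theta$ decrease to $3/(d+1)$ along a sequence.

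Finally, let $\mathcal G_r$ be the set of integers that are not bad for $x$ when $\FF$ consists of the first $r$ elements of $\FF_1$ and $\eps=1/r$. These sets decrease with $r$. For almost every $\tau$ and all $x$, each has lower density at least $1-3/(d+1)$. If $m_r$ increases fast enough, the same is true of $\mathcal G=\bigcup_r(\mathcal G_r\cap[1,m_r])$. Let $\mathcal N$ consist of the integers in $(2^{\ell-1},2^\ell]$ for $\ell\in\mathcal G$. Every limit measure along $\mathcal N$ is $n(\R)$-invariant, and so equals $\mu_\tau$.
\end{proof}

\section{Background on shearing in a family of lattices.}\label{sec:background}
The estimates of this section are uniform over compact subsets of $\Omega$. For a tangent vector $v$ to $\X$, write $v\cdot g$ for its image under right translation. Let $\mathsf e,\mathsf h,\mathsf f$ be the vector fields generating $n,a,\bar n$.

\begin{lem}\label{lem:form}
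There is a continuous $1$-form $\varpi$ on $\X$, with $\varpi(\mathsf e)=1$ and $\varpi(\mathsf h)=\varpi(\mathsf f)=0$, such that
\begin{equation}\label{eq:form}
v\cdot a(L)^{-1}=L\varpi(v)\,\mathsf e+O(\|v\|\log2L)\qquad(L\geq1).
\end{equation}
\end{lem}

\begin{proof}
Choose a smooth complement to the tangent spaces of the fibres. Let $e_k,h_k,f_k$ be the vertical coordinates of $v\cdot a(2)^{-k}$. Its projection $\xi\in\R^d$ does not depend on $k$, and
$$e_{k+1}=2e_k+O(|\xi|),\qquad h_{k+1}=h_k+O(|\xi|),\qquad f_{k+1}=f_k/2+O(|\xi|).$$
So $\varpi(v)=\lim2^{-k}e_k$ exists locally uniformly, and \eqref{eq:form} holds for $L=2^k$. The general case follows on applying $a(y)^{-1}$ with $1\leq y<2$.
\end{proof}

Since $a(L)$ is conjugate to its inverse by a rotation, $a(L)^{\pm1}$ is $O(L)$-Lipschitz on $\X_0$. This gives (D4). The Cartan decomposition then shows that $n(s)$ has derivative $O(1+s^2)$.

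Put $V_v(s)=\varpi(v\cdot n(s))$. The next Lemma is an infinitesimal form of the classical fact that a boundary conjugacy between cocompact Fuchsian groups is fractional linear as soon as it is so on an arc.

\begin{lem}\label{lem:nondeg}
If $V_v$ vanishes on $[0,1]$, then $v=0$.
\end{lem}

\begin{proof}
By \eqref{eq:form}, $\ker\varpi$ consists of the $v$ with $\|v\cdot a(L)^{-1}\|=o(L)$. It is therefore invariant under the lower triangular group $\bar B$, whose elements $b$ have $a(L)ba(L)^{-1}$ bounded.

Lift $v$ to a vector $(\xi,Y_0g_0)$ at $(\tau,g_0)\in\Omega\times G$, where $Y_0\in\mathfrak g$. For $Y\in\mathfrak g$ put
$$Z(Y)=\{g\bar B\in G/\bar B:\ \varpi(\xi,Yg)=0\}.$$
By hypothesis, $Z(Y_0)$ contains an arc of the circle $G/\bar B$. If $Y\neq Y'$, the points of $Z(Y)\cap Z(Y')$ correspond to eigenlines of $Y-Y'$, so there are at most two. Invariance of $\varpi$ under $\Lambda$ gives
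$$\rho_\tau(\lambda)Z(Y)=Z\big(c_\xi(\lambda)+\Ad(\rho_\tau(\lambda))Y\big).$$
So the interiors of the sets $Z(Y)$ are disjoint, and their union is nonempty and $\Gamma_\tau$-invariant. As $\Gamma_\tau$ acts minimally on the circle, they cover it. By connectedness $Z(Y_0)$ is the whole circle, and hence $c_\xi(\lambda)+\Ad(\rho_\tau(\lambda))Y_0=Y_0$ for all $\lambda$. The hypothesis on \eqref{eq:cocycle} forces $\xi=0$. Then $Z(0)$ is also the whole circle, so $Y_0=0$.
\end{proof}

\begin{proof}[Proof of Lem.~\ref{lem:shear}]
Let $q_r$, $0\leq r\leq1$, be the shortest geodesic from $pn(t_I)a(L)$ to $p'n(t_I)a(L)$. It has speed $R/L\leq c_1$. For $t=t_I+sL$ put
$$w_r(t)=L\int_0^rV_{\dot q_{r'}}(s)\,dr',\qquad w=w_1.$$
Then $w/R$ is an average of functions $V_v$ with $\|v\|=1$. These form a bounded equicontinuous family. By Lem.~\ref{lem:nondeg} and compactness, they satisfy $\max_{[0,1]}|V_v|\geq2c_0$ for some $c_0>0$. If $c_1$ is small, the unit vectors in the average are close to one another, and so $\max|w|\geq c_0R$.

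The path $y_r=q_rn(s)a(L/K)^{-1}$ runs from $pn(t)a(K)$ to $p'n(t)a(K)$. By \eqref{eq:form},
$$\dot y_r=K^{-1}(\partial_rw_r)\,\mathsf e+O\big((R/L)\log(2L/K)\big).$$
Therefore the path $y_r\,n((w_1-w_r)/K)$, which joins $pn(t+w(t))a(K)$ to $p'n(t)a(K)$, has speed $O\big((1+R)^2(R/L)\log(2L/K)\big)$. Multiplying its length by $K$ gives \eqref{eq:shear}.
\end{proof}

\end{document}
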